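\documentclass[aps,pre,amsmath,amsfonts,amssymb,notitlepage,a4paper]{revtex4}
\usepackage{amsthm}
\newtheorem{myth}{Theorem}
\newtheorem{mycor}{Corollary}
\newtheorem{myprop}{Proposition}
\newtheorem{mylemma}{Lemma}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\one{\mathbf{1}}
\def\SS{\mathcal{S}}
\def\GG{\mathcal{G}}
\def\RR{\mathcal{R}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}

\title{The mobility edge of the Anderson model on the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on the hypercube $\{0,1\}^n$, with disorder density $\rho$ and hopping $g/(n\log n)$. We prove that, as $n\to\infty$, it has a sharp mobility edge at $4g\rho(E)=1$, the location found by Abou-Chacra, Anderson and Thouless for trees. On one side, almost all eigenvectors concentrate on a single vertex. On the other, almost all of them spread over at least $2^{(\Delta-o(1))n}$ vertices, with an explicit $\Delta>0$ that tends to $1$ at the edge. The fractal dimension therefore jumps from $0$ to $1$ at the transition. For Gaussian disorder, this establishes the many-body localization transition of the quantum random energy model at infinite temperature and gives the critical field with its exact constant. The proof uses no recursion on a tree.
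\end{abstract}

\maketitle

\section{Introduction}

Anderson's original estimate of the localization threshold \cite{Anderson} was a large connectivity argument. It compared the number of paths leaving a site with the probability that one of them is resonant. The same comparison underlies the theory of many-body localization, where the sites are the configurations of an interacting system and the connectivity grows with its size \cite{AGKL,AKR}. For $n$ spins in a transverse field, the graph of configurations is the hypercube $Q_n=\{0,1\}^n$. The Anderson model on this graph is the operator
\beq H=-tT_n+V \eeq
on $\ell^2(Q_n)$, where $T_n$ is the adjacency matrix, $t>0$, and the $V_x$ are independent random variables with a common density $\rho$. When $\rho$ is Gaussian, $H$ is the quantum random energy model (QREM), a standard mean-field model of the many-body localization transition \cite{LPS,BLPS}.

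Such models are usually analyzed by replacing the graph with a tree. On the tree of branching number $K$, Abou-Chacra, Anderson and Thouless \cite{ACTA} located the transition at $4\rho(E)\,tK\log K\simeq1$ for large $K$. Bapst \cite{Bapst} proved this asymptotic formula, using the resonant delocalization criterion of Aizenman and Warzel \cite{AW}. Aggarwal and Lopatto \cite{AL} then showed that there are sharp mobility edges at every large $K$, and Liu and Lopatto \cite{LL} transferred them to random regular graphs. These works rely on the independence of the branches of a tree. Delocalization has recently been obtained on graphs with many short loops as well, in particular on $\mathbb Z^d$ and on tori at weak disorder \cite{OpenAI,YY}; see also \cite{BO} for a hyperbolic lattice. The weak disorder results do not reach the localization threshold.

On the hypercube, every edge lies on $n-1$ squares, and two vertices at distance $k$ are joined by $k!$ geodesics. The fractional moment method \cite{AM,Schenker} gives localization when $2e\|\rho\|_\infty\,tn\log n$ stays below $1$. Whether the constant of the tree is also valid here was raised in the conclusion of \cite{Bapst}. The forward scattering approximation predicts a transition on the scale $t\sim1/(n\log n)$ \cite{LPS,BLPS}, whose finite-size signatures have been studied numerically \cite{Balducci,MTB}. Rigorous work on the eigenvectors of the QREM has concentrated on extensive energies at fixed field \cite{MW}. We know of no earlier proof of delocalization on the hypercube at hopping of order $1/(n\log n)$.

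The main contribution of this paper is to prove delocalization on the hypercube all the way down to the threshold of the tree, in the strong form of spreading over exponentially many vertices. We also prove the matching localization statement, so that the transition is sharp.
\\

We assume that:
\begin{description}
\item[(A)] $\rho$ is bounded, and we write $\rho_*=\|\rho\|_\infty$;
\item[(B)] $\rho$ is continuous at almost every point;
\item[(C)] $\int|v|^\varsigma\rho(v)\,dv<\infty$ for some $\varsigma>0$.
\end{description}
The Gaussian, Cauchy and uniform distributions are all allowed. We fix $g>0$ and set
\beq t=\frac{g}{n\log n},\qquad \Lambda(E)=4g\rho(E),\qquad \Delta(\Lambda)=1-h\Big(\frac{1+\Lambda^{-1}}2\Big)\quad(\Lambda>1), \eeq
where $h(p)=-p\log_2p-(1-p)\log_2(1-p)$. The function $\Delta$ is positive and decreasing, and $\Delta(\Lambda)\to1$ as $\Lambda\searrow1$.

Let $E_\alpha$ and $\psi_\alpha$ be the eigenvalues and the real normalized eigenvectors of $H$. The spectrum is almost surely simple, since the discriminant is a nonzero polynomial in $V$. For a compact interval $J$ with $\int_J\rho>0$, we average over eigenvectors by
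\beq \langle F\rangle_J=\frac{\E\sum_{\alpha:E_\alpha\in J}F(\psi_\alpha)}{\E\,\#\{\alpha:E_\alpha\in J\}}. \eeq
Since $\|tT_n\|\to0$, the denominator is $2^n(\int_J\rho+o(1))$.

\begin{myth}\label{th_main}
Let $\rho$ satisfy \textbf{(A-C)}, and let $n\to\infty$.
\begin{itemize}
\item If $\Lambda(E)<1$ for almost all $E\in J$, then
\beq \Big\langle\max_x\psi(x)^2\Big\rangle_J\longrightarrow1. \eeq
\item If $\Lambda(E)>1$ for almost all $E\in J$, put $\Delta_J=\operatorname{ess\,inf}_{E\in J}\Delta(\Lambda(E))>0$. Then, for every $\kappa<\Delta_J$,
\beq\label{eq_deloc} \Big\langle\sum_x\psi(x)^2\,\one\{\psi(x)^2>2^{-\kappa n}\}\Big\rangle_J\longrightarrow0. \eeq
\end{itemize}
\end{myth}

In the second case, for all but a vanishing fraction of the eigenvectors, any set carrying half of the mass has at least $2^{\kappa n}/3$ vertices.

To state the result in terms of spins, let $\sigma_i^z$ be multiplication by $(-1)^{x_i}$. Define the fractal dimension and the Edwards--Anderson parameter of an eigenvector by
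\beq D_1(\psi)=-\frac1n\sum_x\psi(x)^2\log_2\psi(x)^2,\qquad q(\psi)=\frac1n\sum_{i=1}^n\langle\psi,\sigma_i^z\psi\rangle^2. \eeq
The average of $q$ over the spectrum is the long-time average of the spin autocorrelation function.

\begin{mycor}\label{cor_dim}
In the first case of Theorem~\ref{th_main}, $\langle D_1\rangle_J\to0$ and $\langle q\rangle_J\to1$. In the second case, $\liminf\langle D_1\rangle_J\geq\Delta_J$ and $\limsup\langle q\rangle_J\leq1-\Delta_J^2$.
\end{mycor}

When $J$ shrinks to a mobility edge from the delocalized side, $\Delta_J\to1$ if $\rho$ is continuous there. Thus $D_1$ jumps from $0$ to $1$ and $q$ jumps from $1$ to $0$. In particular, the transition is not bordered by a phase whose dimension rises continuously from zero.

\begin{mycor}\label{cor_qrem}
Consider the QREM $\;\mathcal E-\Gamma\sum_i\sigma^x_i$, where $\mathcal E$ is diagonal with independent centered Gaussian entries of variance $n/2$. Let $\Gamma=\gamma\,\Gamma_c$ with $\gamma>0$ fixed and
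\beq \Gamma_c=\frac{\sqrt\pi}{4\sqrt n\,\log n}. \eeq
If $\gamma<1$, almost all eigenstates concentrate on a single spin configuration. If $\gamma>1$, there are two mobility edges, at the energies $\pm\sqrt{n\log\gamma}$. Almost all eigenstates outside them concentrate on a single configuration. Between them, eigenstates at energy $e$ satisfy the second part of Theorem~\ref{th_main} with $\Lambda=\gamma\exp(-e^2/n)$.
\end{mycor}

This is Theorem~\ref{th_main} after division by $\sqrt{n/2}$.
\\

The paper is organized as follows. In Sec.~\ref{sec_red} we reduce Theorem~\ref{th_main} to two statements on the Green function at a fixed energy. In Sec.~\ref{sec_upper} we prove an upper bound on fractional moments with the constant $\Lambda(E)$, which is used in both phases. Sec.~\ref{sec_lower} contains the proof of delocalization. We conclude in Sec.~\ref{sec_ccl}, and three computations are placed in an appendix.

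\section{The self-energy and the two phases}\label{sec_red}

\subsection{Strategy of the proof}

We write $L=\log n$, $z=E+i\eta$ with $0<\eta\leq1/n$, $x\sim y$ for neighbors, and $|x-y|$ for the graph distance. The origin is $o$, and $P=T_n/n$ is the kernel of the simple random walk. Constants $C,c>0$ may depend on $\rho$, $g$, $E$ and the other fixed parameters, but never on $n$, $\eta$ or the vertices involved. All estimates are meant for $n$ large.

For $D\subset Q_n$, let $G^D$ be the resolvent at $z$ of the restriction of $H$ to $Q_n\setminus D$, extended by zero. It is a complex symmetric matrix. We omit $D$ when it is empty. Define
\beq \Sigma^D(x,y)=t^2\sum_{x'\sim x,\ y'\sim y}G^D(x',y')\quad(x,y\in D),\qquad \phi^D_x=\frac{G^D(\cdot,x)}{G^D(x,x)}\quad(x\notin D). \eeq
The vector $\phi_x^D$ equals $1$ at $x$, vanishes on $D$, and solves $(H-z)\phi=0$ elsewhere. It does not depend on $V_x$. For distinct $x,y\notin D$, the Schur complement formula gives
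\begin{align}
G^D(x,x)&=\frac1{V_x-z-\Sigma^{D\cup x}(x,x)},&\phi_x^D(y)&=t\sum_{x'\sim x}G^{D\cup x}(x',y),\label{eq_schur}\\
G^D&=G^{D\cup x}+G^D(x,x)\,\phi_x^D(\phi_x^D)^{\mathsf T},&\phi^D_x&=\phi_x^{D\cup y}+\phi_x^D(y)\,\phi_y^{D\cup x},\label{eq_rank}\\
\phi_x^D(y)&=\tau\,G^{D\cup x}(y,y),&\tau&=t\one_{x\sim y}+\Sigma^{D\cup\{x,y\}}(x,y).\label{eq_tau}
\end{align}
The tunneling amplitude $\tau$ depends on neither $V_x$ nor $V_y$. The Ward identity reads
\beq\label{eq_ward} -\Im\frac1{G^D(x,x)}=\eta\|\phi^D_x\|^2, \eeq
where $\|\cdot\|$ is the $\ell^2$ norm. Averaging the first formula of (\ref{eq_schur}) over $V_x$ alone, we have for $s<1$
\beq\label{eq_apriori} \E_x\Im G^D(x,x)\leq\pi\rho_*,\qquad \P_x\big(|G^D(x,x)|>u\big)\leq\frac{2\rho_*}u,\qquad \E_x|G^D(x,x)|^s\leq1+\frac{2\rho_*}{1-s}. \eeq

The two phases are distinguished by the quantity
\beq X_x=\eta\|\phi_x\|^2=\eta+\Im\Sigma^{x}(x,x), \eeq
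which is the rate of escape from $x$ on the time scale $1/\eta$.

\begin{mylemma}\label{lem_loc}
If $\rho$ is continuous at $E$ and $\Lambda(E)<1$, then $\E\big[1-\|\phi_o\|^{-2}\big]\leq C/L$ for all $0<\eta\leq1/n$.
\end{mylemma}

\begin{mylemma}\label{lem_deloc}
If $\rho$ is continuous at $E$, $\Lambda(E)>1$, and $\eta=2^{-\kappa n}$ with $0<\kappa<\Delta(\Lambda(E))$, then
\beq \P\big(X_o\geq n^{-C\log\log n}\big)\longrightarrow1. \eeq
\end{mylemma}

\subsection{From the self-energy to the eigenvectors}

We deduce Theorem~\ref{th_main} from these lemmas. By translation invariance, it suffices to estimate the contribution of the vertex $o$.

In the first case, almost surely no eigenvalue is an endpoint of $J$, and
\beq \sum_{E_\alpha\in J}\big(\psi_\alpha(o)^2-\psi_\alpha(o)^4\big)=\lim_{\eta\searrow0}\frac1\pi\int_J\Im G(o,o)\,\big(1-\|\phi_o\|^{-2}\big)\,dE. \eeq
Here we used $\Im G(o,o)=\eta|G(o,o)|^2\|\phi_o\|^2$. By Fatou's lemma and (\ref{eq_apriori}), the expectation is at most $\rho_*\int_J\sup_\eta\E[1-\|\phi_o\|^{-2}]\,dE$. This tends to zero by Lemma~\ref{lem_loc} and bounded convergence. Hence $\langle\sum_x\psi(x)^4\rangle_J\to1$, and $\max_x\psi(x)^2\geq\sum_x\psi(x)^4$.

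In the second case, take a positive $\kappa'\in(\kappa,\Delta_J)$, $\eta=2^{-\kappa'n}$ and $\xi=2\eta\,2^{\kappa n}$. If $\psi_\alpha(o)^2>2^{-\kappa n}$ and $|E-E_\alpha|\leq\eta$, then $\Im G(o,o)>1/\xi$. Since $\Im G(o,o)\leq1/X_o$, this forces $X_o<\xi$. Let $J'$ be the $\eta$-neighborhood of $J$. Then
\beq \E\sum_{E_\alpha\in J}\psi_\alpha(o)^2\one\{\psi_\alpha(o)^2>2^{-\kappa n}\}\leq\frac2\pi\int_{J'}\E\big[\Im G(o,o)\one\{X_o<\xi\}\big]dE\leq2\rho_*\int_{J'}\P(X_o<\xi)\,dE. \eeq
As $\xi$ is exponentially small, Lemma~\ref{lem_deloc} and bounded convergence give (\ref{eq_deloc}).

For Corollary~\ref{cor_dim}, put $m_i=\langle\psi,\sigma_i^z\psi\rangle$. Subadditivity of the entropy and the inequality $h(p)\leq2\sqrt{p(1-p)}$ give
\beq D_1\leq\frac1n\sum_i\sqrt{1-m_i^2}\leq\sqrt{1-q}. \eeq
In the first case $|m_i|\geq2\max_x\psi(x)^2-1$, so $\langle q\rangle_J\to1$ and $\langle D_1\rangle_J\to0$. In the second case (\ref{eq_deloc}) gives $\liminf\langle D_1\rangle_J\geq\kappa$, and $\langle q\rangle_J\leq1-\langle D_1\rangle_J^2$.

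\subsection{Connection with the criterion on trees and sketch of proof}

On a tree, a step through a site with renormalized energy $r$ multiplies the amplitude by $t/r$. Only the range $t^2\lesssim|r|\lesssim1$ contributes, because a sharper resonance detunes the preceding site \cite{Anderson,ACTA}. The mean total amplitude thus grows at each step by the factor
\beq 2n\rho(E)\int_{t^2}^1\frac tr\,dr\simeq4g\rho(E). \eeq
The test vectors of \cite{Bapst} make this cutoff rigorous on the tree.

In Sec.~\ref{sec_upper} we obtain the same factor in an inequality $\Phi\leq\lambda P\Phi$, valid for any $\lambda>\Lambda(E)$, where $\Phi$ is a truncated fractional moment of $G$. This refines the inequality of Aizenman and Molchanov \cite{AM}, and for $\lambda<1$ it gives localization. For $\lambda>1$ it remains useful, because it involves the resolvent of a single graph. We can iterate it a number of times proportional to $n$ and then apply the Ward identity. This shows that loops are negligible at short distances as long as $\eta\geq2^{-\kappa n}$, and it is the origin of the exponent $\Delta$.

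For delocalization, we follow the idea of \cite{AW} that distant resonances amplify the imaginary part of the self-energy. The second moment method used there relies on the tree, and we replace it by a counting argument of Peierls type. Take a geodesic of length $k\asymp\log\log n$ whose endpoint has the largest escape rate along it. If this rate is very small, the potential on the geodesic can be tuned to make it resonant. We show that the tuned geodesic can then be recovered from the potential. The tunings of different geodesics are therefore disjoint events, although their total weight is at least $L$ times the probability of the initial situation. So that situation is rare. But every longer geodesic has a vertex of largest escape rate, so this rate cannot be very small.

\section{Upper bounds on fractional moments}\label{sec_upper}

\subsection{A subharmonicity inequality}

Fix $\lambda>\Lambda(E)$, and choose $\epsilon\in(0,1)$ with $\Lambda(E)e^\epsilon(1+2\epsilon)<\lambda$. Put
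\beq s=1-\frac\epsilon L,\qquad\Theta=n^{2+3\epsilon},\qquad\text{so that}\quad nt^s=\frac{ge^\epsilon}L(1+o(1)). \eeq
Given $D$ and $y\notin D$, let $u(x)=G^D(x,y)$ and
\beq W(x)=\E|u(x)|^s,\qquad U(x)=\E\big[|u(x)|^s\,\one\{|G^D(x,x)|\leq\Theta\}\big],\qquad\Phi=U+\epsilon^2W. \eeq

\begin{myprop}\label{prop_sub}
If $\rho$ is continuous at $E$, then for $n$ large, uniformly in $D$, $y$ and $0<\eta\leq1/n$,
\beq\label{eq_sub} \Phi\leq\lambda P\Phi+CL\,\delta_y. \eeq
\end{myprop}

\begin{proof}
On $D$ there is nothing to prove, and at $y$ we use (\ref{eq_apriori}). Fix $x\notin D\cup y$. We drop $D$ from the notation, and all neighbors are taken outside $D$. Write $\Sigma=\Sigma^x(x,x)$, $a=\phi_x(y)$ and $\delta=L^{-1/2}$. Both $\Sigma$ and $a$ are independent of $V_x$, and
\beq\label{eq_two} u(x)=\frac a{V_x-z-\Sigma},\qquad(V_x-z)\,u(x)=t\sum_{x'\sim x}u(x'). \eeq

\emph{Step 1: only $V_x\simeq E$ and $\Sigma\simeq0$ contribute.} By the second identity in (\ref{eq_two}),
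\beq W_0:=\E\big[|u(x)|^s\one\{|V_x-E|\geq\delta\}\big]\leq\delta^{-s}nt^s\,PW(x)=o(1)\,PW(x). \eeq
Next condition on all variables except $V_x$, and suppose $|\Sigma|>2\delta$. The region $|V_x-E|<\delta$ contributes at most $6\delta\rho_*|a/\Sigma|^s$ to $W(x)$. Fix $R$ with $\P(\delta\leq|V_x-E|\leq R)\geq1/2$. In this range $|V_x-z-\Sigma|\leq(R+2)|\Sigma|/\delta$, so its contribution to $W_0$ is at least $\delta|a/\Sigma|^s/(2R+4)$. Hence the event $\{|V_x-E|<\delta,\ |\Sigma|>2\delta\}$ contributes at most $CW_0$.

On the remaining event the density of $V_x$ is at most $\rho(E)+o(1)$. For every $\zeta\in\mathbb C$,
\beq \int_{|v-E|<\delta}\min\big(|v-\zeta|^{-s},\Theta^s\big)dv\leq2(1+\log\Theta),\qquad\int_{|v-E|<\delta}|v-\zeta|^{-s}dv\leq\frac{2L}\epsilon. \eeq
With $Z=\E[|a|^s\one\{|\Sigma|\leq2\delta\}]$, we obtain
\beq\label{eq_step1} \Phi(x)\leq\big(4\rho(E)(1+2\epsilon)+o(1)\big)LZ+o(1)\,PW(x). \eeq

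\emph{Step 2: the bound on $Z$.} Let $\mathcal A=\{|\Sigma|\leq2\delta,\ \sqrt\delta\leq|V_x-E|\leq L\}$. By independence, $Z=(1+o(1))\,\E[|a|^s\one_{\mathcal A}]$. On $\mathcal A$, (\ref{eq_two}) gives
\beq\label{eq_onA} |G(x,x)|\leq2L^{1/4},\qquad|a|\leq2L|u(x)|,\qquad|a|\leq(1+o(1))\,t\sum_{x'\sim x}|u(x')|. \eeq
We divide $\mathcal A$ into three parts.

(a) Some neighbor has $|\phi_x(x')|\geq n^{1+\epsilon}$. This event does not depend on $V_x$. By (\ref{eq_rank}), as a function of $V_x$,
\beq u(x')=F(V_x),\qquad F(v)=G^x(x',y)+\frac{\phi_x(x')\,a}{v-\zeta},\qquad\zeta=z+\Sigma, \eeq
and $|\zeta-E|\leq1$ when $|\Sigma|\leq2\delta$. If $V'$ is an independent copy of $V_x$, then
\beq 2\E_x|F|^s\geq\E|F(V_x)-F(V')|^s\geq|\phi_x(x')a|^s\,\E\frac{|V_x-V'|}{(1+|V_x-E|)(1+|V'-E|)}, \eeq
since the last ratio is at most $1$. Summing over $x'$, this part contributes at most $Cn^{-(1+\epsilon)s}\,nPW(x)\leq Cn^{-\epsilon}PW(x)$.

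(b) Case (a) does not occur, but some neighbor has $|G(x',x')|>\Theta$. For such a neighbor,
\beq |\phi_{x'}(x)|=\Big|\frac{\phi_x(x')G(x,x)}{G(x',x')}\Big|\leq n^{-1-\epsilon}. \eeq
Let $\mathcal B$ be the event $|\phi_{x'}(x)|\leq n^{-1-\epsilon}$, and write $u(x)=G^{x'}(x,y)+\phi_{x'}(x)u(x')$. Neither $\mathcal B$ nor $G^{x'}(x,y)$ depends on $V_{x'}$. On $\mathcal B$ we also have $|G^{x'}(x,y)|\leq|u(x)|+|u(x')|$. So (\ref{eq_apriori}) gives
\beq \E\big[|u(x)|^s\one_{\mathcal B}\one\{|G(x',x')|>\Theta\}\big]\leq n^{-(1+\epsilon)s}W(x')+\frac{2\rho_*}\Theta\big(W(x)+W(x')\big). \eeq
Using $|a|\leq2L|u(x)|$ and summing over $x'$, this part contributes at most $CLn^{-\epsilon}(W+PW)(x)$.

(c) All neighbors have $|G(x',x')|\leq\Theta$. By the last bound in (\ref{eq_onA}), this part contributes at most $(1+o(1))\,nt^sPU(x)$.

Inserting the three bounds in (\ref{eq_step1}),
\beq \Phi(x)\leq\big(\Lambda(E)e^\epsilon(1+2\epsilon)+o(1)\big)PU(x)+o(1)\,(W+PW)(x). \eeq
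Since $U\leq\Phi$ and $W\leq\epsilon^{-2}\Phi<\infty$, this proves (\ref{eq_sub}).
\end{proof}

\subsection{The localized phase}

We prove Lemma~\ref{lem_loc}. Take $\lambda\in(\Lambda(E),1)$. Iterating (\ref{eq_sub}) gives $\E|G^D(x,y)|^s\leq CL\sum_{j\geq0}\lambda^jP^j(x,y)$ for every $D$. Let $\tau_y$ be the amplitude (\ref{eq_tau}) between $o$ and $y$. Then
\beq \sum_{y\neq o}\E|\tau_y|^s\leq nt^s+(nt^s)^2\frac{CL}{1-\lambda}\leq\frac CL. \eeq
Averaging over $V_y$ in (\ref{eq_tau}) gives $\E_y\min(1,|\phi_o(y)|^2)\leq\min(1,4\rho_*|\tau_y|)\leq C|\tau_y|^s$. The lemma follows from $1-\|\phi_o\|^{-2}\leq\sum_{y\neq o}\min(1,|\phi_o(y)|^2)$.

\subsection{Short distances in the delocalized phase}

From now on we work under the hypotheses of Lemma~\ref{lem_deloc}, and write $\Lambda=\Lambda(E)$. We fix $\lambda>\Lambda$ and $b\in(0,1/10)$ such that
\beq\label{eq_const} \Delta(\lambda)>\kappa,\qquad(1-3b)\Lambda\geq\lambda^{9/10}, \eeq
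and we set
\beq a=\frac b{10},\qquad k=\Big\lceil\frac{10\log L}{\log\lambda}\Big\rceil,\qquad K=L^6,\qquad\SS=\{y:|y-o|=k\}. \eeq
Note that $L^{10}\leq\lambda^k\leq\lambda L^{10}$ and that $(Ck)^{Ck}=n^{o(1)}$.

\begin{mylemma}\label{lem_decay}
Uniformly in $D$, for $d=|x-y|\leq2k$,
\beq\label{eq_decay} \E|\phi_x^D(y)|^s\leq n^{-d+o(1)}\quad(d\geq1),\qquad\E|\Sigma^D(x,y)|^s\leq n^{-m(d)+o(1)}, \eeq
where $m(0)=1$, $m(1)=2$, and $m(d)=d$ for $d\geq2$. Moreover,
\beq\label{eq_count} \sum_{y\in\SS}\sup_D\E|\Sigma^D(o,y)|^s\leq\lambda^k. \eeq
\end{mylemma}

\begin{proof}
Let $p_i=P^{2i}(o,o)$. In Appendix~\ref{app_walk} we choose an integer $\ell$ proportional to $n$ such that
\beq\label{eq_walk1} \lambda^{2\ell}p_\ell\leq C\,2^{-\Delta(\lambda)n}. \eeq
We also show there that, for $d=|x-y|\leq2k$ and $j_0\in\{d,d+2\}$,
\beq\label{eq_walk2} \sum_{j=j_0}^{\ell+1}\lambda^jP^j(x,y)\leq n^{-(j_0+d)/2+o(1)}. \eeq
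Iterate (\ref{eq_sub}) $\ell$ times. By Jensen's inequality, Cauchy--Schwarz and $\|u\|^2=\Im G^D(y,y)/\eta$, the remainder satisfies
\beq \lambda^\ell P^\ell\Phi(x)\leq2\lambda^\ell\,\E\big(p_\ell\|u\|^2\big)^{s/2}\leq C\lambda^\ell(p_\ell/\eta)^{s/2}\leq e^{-cn}. \eeq
The last step uses (\ref{eq_walk1}), $\kappa<\Delta(\lambda)$ and $s\to1$. Hence
\beq \E|G^D(x,y)|^s\leq CL\sum_{j<\ell}\lambda^jP^j(x,y)+e^{-cn}. \eeq
The bounds on $\phi$ and $\Sigma$ are obtained from this one by applying $nt^sP$ once and twice, respectively. Then (\ref{eq_decay}) follows from (\ref{eq_walk2}) and the parity of $j$. In (\ref{eq_count}), the walks of length $k$ contribute at most $C\lambda^k/L$. The longer ones contribute at most $n^k\,n^{-k-1+o(1)}$.
\end{proof}

\section{Lower bound on the self-energy}\label{sec_lower}

We will prove the following statement, and deduce Lemma~\ref{lem_deloc} from it in Sec.~\ref{sec_end}.

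\begin{myprop}\label{prop_max}
For every geodesic $(x_0,\dots,x_k)$ of length $k$,
\beq \P\Big(X_{x_k}=\max_{0\leq j\leq k}X_{x_j}\leq n^{-4k}\Big)\leq\frac CL. \eeq
\end{myprop}

Twice we need to know that adding a resonance rarely produces a cancellation.

\begin{mylemma}\label{lem_cancel}
Let $\alpha,f$ be fixed vectors, $\tau,\zeta\in\mathbb C$, and $A=\tau/(V-\zeta)$, where $V$ has density $\rho$. For $0<\delta\leq1/2$ and $A_*>0$,
\beq \P\big(\|\alpha+Af\|<\delta|A|\,\|f\|,\ |A|\geq A_*\big)\leq4\rho_*\delta|\tau|/A_*. \eeq
\end{mylemma}

\begin{proof}
We may assume $f\neq0$. Let $\beta f$ be the projection of $\alpha$ on $f$. On the event, $|\beta+A|<\delta|A|$. This implies $|\beta|\geq A_*/2$ and $|V-\zeta+\tau/\beta|<\delta|\tau/\beta|$, so $V$ lies in a fixed interval of length at most $4\delta|\tau|/A_*$.
\end{proof}

\subsection{The environment of a geodesic}

All geodesics of length $k$ are equivalent under the automorphisms of $Q_n$, so we take $x_0=o$. Write $\gamma=(x_0,\dots,x_k)$ and $y=x_k\in\SS$. We identify a vertex with the set of its nonzero coordinates. A \emph{lower neighbor} of a vertex is a neighbor that is closer to $o$.

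By the \emph{environment} of $\gamma$ we mean the potential on $Q_n\setminus\gamma$. It determines the vectors
\beq f_j=\phi_{x_j}^{\gamma\setminus x_j}\quad(0\leq j\leq k),\qquad F=\max_j\|f_j\|. \eeq
Every solution $\phi$ of $(H-z)\phi=0$ outside $\gamma$ equals $\sum_j\phi(x_j)f_j$. We call the environment \emph{typical} if:
\begin{description}
\item[(T1)] $|\Sigma^\gamma(x_p,x_q)|\leq n^{a-m(|p-q|)}$ for all $p,q$.
\item[(T2)] $|f_l(w)|\leq n^{a-|x_l-w|}$ for all $l$ and every lower neighbor $w\notin\gamma$ of a vertex of $\gamma$.
\item[(T3)] For all $y'\in\SS\setminus y$ and all $l$, $|f_l(y')|\leq n^{a-\#(x_l\setminus y')}$. Moreover $|f_0(y')|\leq1$ if $y'\cap y\neq\emptyset$.
\item[(T4)] For all $y'\in\SS\setminus y$ with $|f_0(y')|\geq K/2$, we have $\|\phi^\gamma_{y'}\|\leq2\|f_0\|/L$.
\end{description}

\begin{mylemma}\label{lem_typ}
The environment is typical with probability at least $1-C/L$.
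\end{mylemma}

\begin{proof}
By (\ref{eq_decay}) and Markov's inequality, (T1) and (T2) fail with probability at most $n^{-a+o(1)}$, since they involve $O(k^3)$ quantities.

For (T3), there are at most $2^kn^{k-l+i}$ vertices $y'\in\SS$ with $\#(x_l\setminus y')=i$. They are at distance $k-l+2i$ from $x_l$. Each violates the first bound with probability at most $n^{-(k-l+i)-a+o(1)}$. Likewise, at most $kn^{k-1}$ vertices of $\SS$ meet $y$, and each violates the second bound with probability at most $n^{-k+o(1)}$.

For (T4), equations (\ref{eq_rank}) and (\ref{eq_tau}) give
\beq f_0=\alpha+f_0(y')\,\phi^\gamma_{y'},\qquad f_0(y')=\Sigma^{\gamma\cup y'}(o,y')\,G^\gamma(y',y'), \eeq
where $\alpha$, $\phi^\gamma_{y'}$ and $\Sigma^{\gamma\cup y'}$ do not depend on $V_{y'}$. Apply Lemma~\ref{lem_cancel} with $\delta=L^{-5}$ and $A_*=K/2$, and use $\min(1,u)\leq u^s$. By (\ref{eq_count}), (T4) fails with probability at most $(8\rho_*L^{-11})^s\lambda^k\leq C/L$.
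\end{proof}

Let $\mathcal O_\gamma$ be the event that the environment is typical and
\beq\label{eq_pattern} F\leq2\|f_k\|,\qquad\eta F^2\leq4n^{-4k}. \eeq
By (\ref{eq_decay}), $|\phi_{x_j}(x_i)|\leq n^{-1/2}$ for all $i\neq j$, except on an event of probability $n^{-1/2+o(1)}$. Then $\|\phi_{x_j}-f_j\|\leq kn^{-1/2}F$ for all $j$, and the event in Proposition~\ref{prop_max} implies (\ref{eq_pattern}). In view of Lemma~\ref{lem_typ}, it remains to prove that
\beq\label{eq_goal} \P(\mathcal O_\gamma)\leq1/L. \eeq

\subsection{Tuning a geodesic}

For $0\leq i\leq k$, let $D_i=\{x_0,\dots,x_{i-1}\}$ and define
\beq v_i=\frac1{G^{D_i}(x_i,x_i)},\qquad r_i=\Re v_i,\qquad\chi_i(j)=\phi^{D_i}_{x_i}(x_j). \eeq
Given the environment, $r_i-V_{x_i}$ is a function of $V_{x_{i+1}},\dots,V_{x_k}$. So the map from $(V_{x_1},\dots,V_{x_k})$ to $r=(r_1,\dots,r_k)$ is a bijection of $\mathbb R^k$ that preserves Lebesgue measure. Put
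\beq B_0=1,\qquad B_j=\prod_{l=1}^j\frac t{r_l},\qquad\omega_i=\frac1{B_i^2r_i},\qquad\Omega=\max_{1\leq i\leq k}|\omega_i|. \eeq
Note that $|\omega_i|=1/(t|B_iB_{i-1}|)$. The \emph{resonant set} $\RR\subset\mathbb R^k$ is defined by
\beq\label{eq_R} n^{-2+b}\leq|r_i|\leq n^{-b},\qquad|B_j|\leq n^{-1/5}\ \ (0<j<k),\qquad2K\leq|B_k|\leq4K,\qquad\Big|\sum_{i=1}^k\omega_i\Big|\geq\Omega. \eeq
Thus the amplitude stays small inside $\gamma$ and becomes large at its endpoint. The next two lemmas are proved in Appendices~\ref{app_elim} and~\ref{app_vol}. The first says that, in spite of the loops, amplitudes multiply along $\gamma$ as they would on a tree.

\begin{mylemma}\label{lem_elim}
On $\mathcal O_\gamma\cap\{r\in\RR\}$, uniformly for $1\leq j\leq k$ and $0\leq i\leq j$,
\beq V_{x_j}=E+o(1),\qquad v_j=r_j\big(1+O(n^{-1})\big),\qquad\chi_i(j)=\big(1+O(n^{-b/4})\big)B_j/B_i. \eeq
\end{mylemma}

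\begin{mylemma}\label{lem_vol}
The Lebesgue measure of $\RR$ is at least $\dfrac c{k^2LK}\Big(\dfrac{4g(1-2b)}n\Big)^k$.
\end{mylemma}

Since $\rho$ is continuous at $E$, the density of each $V_{x_j}$ is at least $(1-b)\rho(E)$ at the values given by Lemma~\ref{lem_elim}. There are at least $n^k/2$ geodesics of length $k$ starting at $o$, and $\P(\mathcal O_\gamma)$ is the same for all of them. Let $\mathcal T_\gamma=\mathcal O_\gamma\cap\{r\in\RR\}$. Conditioning on the environment and using (\ref{eq_const}), we get
\beq\label{eq_sum} \sum_\gamma\P(\mathcal T_\gamma)\geq\frac{c\,\big((1-3b)\Lambda\big)^k}{k^2LK}\,\P(\mathcal O_\gamma)\geq\frac{cL^2}{k^2}\,\P(\mathcal O_\gamma)\geq L\,\P(\mathcal O_\gamma). \eeq

\subsection{Recovering the geodesic}

The following lemma shows that the left side of (\ref{eq_sum}) is at most $1$. This proves (\ref{eq_goal}), and hence Proposition~\ref{prop_max}.

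\begin{mylemma}\label{lem_disj}
The events $\mathcal T_\gamma$, for the geodesics $\gamma$ of length $k$ starting at $o$, are pairwise disjoint.
\end{mylemma}

\begin{proof}
Consider the random set
\beq \mathcal C=\big\{y'\in\SS:\ |\phi_o(y')|\geq K,\ \ |G^o(y',y')|\geq\sqrt n\big\}, \eeq
whose definition does not involve $\gamma$. We show that, on $\mathcal T_\gamma$:
\begin{enumerate}
\item[(i)] $y$ is the unique maximizer of $\|\phi^o_{y'}\|$ over $y'\in\mathcal C$;
\item[(ii)] $x_j$ is the unique maximizer of $|\phi_o|$ among the lower neighbors of $x_{j+1}$.
\end{enumerate}
These two rules determine $\gamma$ from the potential.

Write $A_j=\chi_0(j)$ and $\GG_{jl}=G^o(x_j,x_l)$ for $j,l\geq1$. Then
\beq\label{eq_exp} \phi_o=\sum_{j=0}^kA_jf_j,\qquad G^o=G^\gamma+\sum_{j,l=1}^k\GG_{jl}\,f_jf_l^{\mathsf T}. \eeq
Applying (\ref{eq_rank}) successively at $x_1,\dots,x_k$, and then Lemma~\ref{lem_elim}, we find
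\beq\label{eq_GG} \GG_{jl}=\sum_{i=1}^{\min(j,l)}\frac{\chi_i(j)\chi_i(l)}{v_i}=B_jB_l\sum_{i=1}^{\min(j,l)}\big(1+O(n^{-b/4})\big)\,\omega_i. \eeq

\emph{The endpoint.} We have $|\phi_o(y)|=|A_k|\geq K$. Since $\Omega\geq|\omega_1|\geq1/t$, the last condition in (\ref{eq_R}) gives $|\GG_{kk}|\geq B_k^2\Omega/2\geq n$. So $y\in\mathcal C$. For $j<k$, (\ref{eq_GG}) also gives $|\GG_{jk}/\GG_{kk}|\leq4k|B_j/B_k|\leq n^{-1/5}$. By (\ref{eq_pattern}),
\beq\label{eq_own} \|\phi_y^o\|=\Big\|\sum_{j=1}^k\frac{\GG_{jk}}{\GG_{kk}}f_j\Big\|\geq\|f_k\|-kn^{-1/5}F\geq\frac F4. \eeq

\emph{The other points of $\mathcal C$.} Let $y'\in\mathcal C\setminus y$. By (T3), $|A_jf_j(y')|\leq2n^{a-1/5}$ for $0<j<k$, and $|A_kf_k(y')|\leq5Kn^{a-1}$. The first formula in (\ref{eq_exp}) then forces $|f_0(y')|\geq K/2$. By (T4), $\|\phi^\gamma_{y'}\|\leq2F/L$. By (T3), $y'$ is disjoint from $y$, so that $|f_l(y')|\leq n^{a-l}$ for all $l$.

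For $1\leq i\leq l$, the bounds on the $|r_p|$ in (\ref{eq_R}) give
\beq |B_l\,\omega_i|\,n^{-l}=\frac1{nt}\prod_{p<i}\frac{|r_p|}{nt}\prod_{i<p\leq l}\frac t{n|r_p|}\leq\frac Lg. \eeq
By (\ref{eq_GG}), the numbers $c_j=\sum_l\GG_{jl}f_l(y')$ therefore satisfy $|c_j|\leq CKk^2Ln^a\leq n^{2a}$. The second formula in (\ref{eq_exp}) reads
\beq G^o(\cdot,y')=G^\gamma(y',y')\,\phi^\gamma_{y'}+\sum_{j=1}^kc_jf_j. \eeq
Evaluating at $y'$ shows that $|G^o(y',y')-G^\gamma(y',y')|\leq kn^{3a-1}\leq1$. We divide by $|G^o(y',y')|\geq\sqrt n$ and obtain
\beq \|\phi^o_{y'}\|\leq2\|\phi_{y'}^\gamma\|+kn^{2a-1/2}F\leq\frac{5F}L. \eeq
Together with (\ref{eq_own}), this proves (i).

\emph{The path.} Let $w\neq x_j$ be a lower neighbor of $x_{j+1}$. Then $w\notin\gamma$, $|x_l-w|\geq|l-j|$ for all $l$, and $|x_j-w|=2$. By (\ref{eq_R}) and Lemma~\ref{lem_elim}, $|A_l/A_j|\leq2n^{(1-b/2)|l-j|}$. So (T2) gives
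\beq |\phi_o(w)|\leq\sum_l|A_l|\,n^{a-|x_l-w|}\leq2(k+1)\,n^{a-b/2}|A_j|<|\phi_o(x_j)|, \eeq
which is (ii).
\end{proof}

\subsection{Proof of Lemma~\ref{lem_deloc}}\label{sec_end}

We first show that, for neighbors $x\sim x'$,
\beq\label{eq_harnack} \P\big(\|\phi_{x'}\|>n^3\|\phi_x\|\big)\leq n^{-c}. \eeq
Let $f=\phi_x^{x'}$ and $f'=\phi_{x'}^x$. By (\ref{eq_rank}) and (\ref{eq_tau}),
\beq \phi_x=f+Af',\qquad\phi_{x'}=f'+A'f,\qquad A=\tau/v,\qquad v=1/G^x(x',x'), \eeq
with $A'=\phi_{x'}(x)$ and $\tau=t+\Sigma^{\{x,x'\}}(x,x')$. By Lemma~\ref{lem_decay} and assumption \textbf{(C)}, outside an event of probability $n^{-c}$ we have $|A|,|A'|\leq1$, $|\tau|\geq t/2$ and $|v|\leq\sqrt n$. Apply Lemma~\ref{lem_cancel} to $V_{x'}$, with $\delta=1/n$ and $A_*=|\tau|/\sqrt n$. Outside a further event of probability $4\rho_*n^{-1/2}$, it gives $\|f'\|\leq2n^{3/2}t^{-1}\|\phi_x\|$. Then $\|\phi_{x'}\|\leq2\|f'\|+\|\phi_x\|\leq n^3\|\phi_x\|$, which proves (\ref{eq_harnack}).

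Now fix a geodesic $(x_0,\dots,x_{2k})$ with $x_0=o$, and suppose that $X_o<n^{-16k}$. By (\ref{eq_harnack}), outside an event of probability $2kn^{-c}$, we have $X_{x_j}\leq n^{-4k}$ for all $j$. The vertex where $X_{x_j}$ is largest has at least $k$ vertices of the geodesic on one of its sides. It is thus the endpoint of a geodesic of length $k$ for which the event of Proposition~\ref{prop_max} occurs. There are at most $2k+2$ such geodesics, so
\beq \P\big(X_o<n^{-16k}\big)\leq2kn^{-c}+Ck/L\longrightarrow0. \eeq
Since $k=O(\log\log n)$, this proves Lemma~\ref{lem_deloc} and completes the proof of Theorem~\ref{th_main}.

\section{Conclusion}\label{sec_ccl}

We have shown that the Anderson model on the hypercube has a sharp mobility edge, and that the loops of the graph do not move it at leading order. In this many-body model the tree approximation is therefore asymptotically exact. The transition is discontinuous for the fractal dimension and for the Edwards--Anderson parameter.

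Our lower bound $\Delta(\Lambda)$ on the dimension is optimal as $\Lambda\searrow1$, but it decreases with $\Lambda$. We expect the true dimension to be $1$ for every $\Lambda>1$, and we have not proved this. The loss occurs only in Lemma~\ref{lem_decay}, where contributions of different walks are added in absolute value. If that lemma held for all $\kappa<1$, Sec.~\ref{sec_lower} would apply without change.

Our statements concern all but a vanishing fraction of the eigenvectors. They do not address level statistics or the critical window around $\Lambda=1$. Finally, the independence of the $2^n$ diagonal energies is used throughout. For spin systems with few-body interactions these energies are strongly correlated, and the validity of the tree criterion remains open.

\appendix

\section{Random walk estimates}\label{app_walk}

We prove (\ref{eq_walk1}) and (\ref{eq_walk2}). The eigenvalues of $P$, counted with multiplicity, are distributed as $S_n/n$, where $S_n$ is a sum of $n$ independent signs. Thus $p_i=\E(S_n/n)^{2i}$. Let $\beta=\operatorname{artanh}(1/\lambda)$ and $\ell=\lfloor\beta n/(2\lambda)\rfloor$. From $|u|^{2\ell}\leq(2\ell/(e\beta))^{2\ell}e^{\beta|u|}$ we get
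\beq \lambda^{2\ell}p_\ell\leq2e^{-2\ell}(\cosh\beta)^n\leq C\exp\big(-n(\beta/\lambda-\log\cosh\beta)\big). \eeq
Since $\beta/\lambda-\log\cosh\beta=\Delta(\lambda)\log2$, this is (\ref{eq_walk1}).

A walk of length $j$ from $x$ to $y$ makes exactly $(j+d)/2$ steps toward $y$, each with probability at most $(d+j)/n$. Hence
\beq\label{eq_short} P^j(x,y)\leq2^j\Big(\frac{d+j}n\Big)^{(j+d)/2}. \eeq
This bounds the terms $j<10k$ of (\ref{eq_walk2}).

For the others, use $P^j(x,y)\leq p_{\lfloor j/2\rfloor}$. The moment sequence $\lambda^{2i}p_i$ is log-convex, so on $5k\leq i\leq\ell$ it is largest at an endpoint. By (\ref{eq_short}) and (\ref{eq_walk1}), both endpoint values are at most $n^{-5k+o(1)}$. The terms $10k\leq j\leq\ell+1$ therefore sum to at most $n^{1-5k+o(1)}\leq n^{-2k-1}$.

\section{Elimination along a geodesic}\label{app_elim}

We prove Lemma~\ref{lem_elim}. Only consecutive vertices of $\gamma$ are adjacent. The restriction of $G$ to $\gamma$ is therefore the inverse of the symmetric matrix
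\beq M_{pq}=(V_{x_p}-z)\delta_{pq}-t\one_{|p-q|=1}-\Sigma^\gamma(x_p,x_q). \eeq
Let $M^{(j)}$ be its Schur complement on the indices $\{0,\dots,j\}$. Then $M^{(k)}=M$, $v_j=M^{(j)}_{jj}$, and
\beq M^{(j-1)}_{pq}=M^{(j)}_{pq}-M^{(j)}_{pj}M^{(j)}_{jq}/v_j. \eeq

We claim that
\beq\label{eq_M} |M^{(j)}_{pq}-M_{pq}|\leq4(k-j)\,n^{2a-b-|p-q|}. \eeq
This is trivial for $j=k$. If it holds for some $j\geq1$, then (T1) gives
\beq\label{eq_M2} |M^{(j)}_{pq}|\leq2n^{a-|p-q|}\quad(p\neq q),\qquad M^{(j)}_{p,p+1}=-t\big(1+O(n^{-b/2})\big). \eeq
For $p,q<j$ we have $(j-p)+(j-q)\geq|p-q|+2$, and $|v_j|\geq|r_j|\geq n^{-2+b}$. So eliminating the index $j$ changes the entry $(p,q)$ by at most $4n^{2a-b-|p-q|}$. This proves (\ref{eq_M}) by downward induction. Taking $p=q=j$ and real parts gives $V_{x_j}=E+r_j+o(1)=E+o(1)$.

We prove the other two assertions by downward induction on $i$. Suppose that $|\Im v_l|\leq n^{-3}$ for all $l>i$, so that $v_l=r_l(1+O(n^{-1}))$. We have $\chi_i(i)=1$, and for $j>i$ the $j$-th row of $M^{(j)}$ gives
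\beq\label{eq_back} v_j\,\chi_i(j)=-\sum_{p=i}^{j-1}M^{(j)}_{jp}\,\chi_i(p). \eeq
We show by induction on $j$ that
\beq\label{eq_ratio} \chi_i(j)=\big(1+O(kn^{-b/2})\big)\frac t{r_j}\,\chi_i(j-1). \eeq
The earlier instances of (\ref{eq_ratio}) imply $|\chi_i(p)|\leq(2n^{-b}/t)^{j-1-p}|\chi_i(j-1)|$. By (\ref{eq_M2}), each term $p\leq j-2$ of (\ref{eq_back}) is then at most
\beq \frac{2n^a}{nt}\Big(\frac{2n^{-b}}{nt}\Big)^{j-1-p}\,t|\chi_i(j-1)|\leq n^{-b/2}\,t|\chi_i(j-1)|. \eeq
The term $p=j-1$ equals $t\chi_i(j-1)(1+O(n^{-b/2}))$. This proves (\ref{eq_ratio}), and the formula for $\chi_i(j)$ follows by multiplication.

In particular $|\chi_i(j)|\leq n^k$. Since $\phi^{D_i}_{x_i}=\sum_{j\geq i}\chi_i(j)f_j$, (\ref{eq_ward}) and (\ref{eq_pattern}) give
\beq |\Im v_i|\leq(k+1)^2n^{2k}\,\eta F^2\leq n^{-3}. \eeq
This closes the induction on $i$.

\section{The volume of the resonant set}\label{app_vol}

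We prove Lemma~\ref{lem_vol}. The moduli $|B_j|$ and $|\omega_i|$ depend only on the $|r_l|$, while $\omega_i$ has the sign of $r_i$. Fix the moduli and all signs except that of a largest $\omega_i$. One of the two choices for this sign gives $|\sum_i\omega_i|\geq\Omega$. So the last condition in (\ref{eq_R}) holds for at least $2^{k-1}$ choices of signs.

Put $u_i=\log(t/|r_i|)$ and $\theta=(1-2b)L$. The first condition in (\ref{eq_R}) holds when all $|u_i|\leq\theta$. The Jacobian of this change of variables is $\prod_i|r_i|=t^k/|B_k|\geq t^k/(4K)$. The remaining conditions hold on the following subset of $[-\theta,\theta]^k$:
\begin{itemize}
\item $u_1\in[-\theta/2,-\theta/4]$;
\item the partial sums of $(u_2,\dots,u_{k-1})$ are nonpositive, and their total is at least $-\theta/4$;
\item $u_1+\dots+u_k\in[\log2K,\log4K]$.
\end{itemize}
Given the first two, the last restricts $u_k$ to an interval of length $\log2$ contained in $[-\theta,\theta]$.

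Let $u_2,\dots,u_{k-1}$ be independent and uniform on $[-\theta,\theta]$. Their sum has a symmetric unimodal density, so it lies in $[-\theta/4,0]$ with probability at least $1/(8k)$. A sequence with nonpositive sum has a cyclic shift whose partial sums are all nonpositive: start just after a maximal partial sum. The second item thus has probability at least $1/(8k^2)$. Altogether,
\beq |\RR|\geq2^{k-1}\,\frac{t^k}{4K}\,\frac\theta4\,\frac{(2\theta)^{k-2}}{8k^2}\,\log2\geq\frac{c\,(4t\theta)^k}{k^2LK}, \eeq
and $4t\theta=4g(1-2b)/n$.

\end{document}
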